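\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\env}{\mathcal{E}}

\begin{document}
\title[Minimax risk in many-armed bandit experiments]{Minimax risk and optimal policies in many-armed bandit experiments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact asymptotic characterization of minimax regret in stochastic bandit experiments with many arms. With $K$ arms, $n$ periods and Gaussian rewards of variance $\sigma^2$, minimax expected regret equals $(\kappa+o(1))\sigma\sqrt{Kn}$ as $K$ and $n/K$ grow. The constant $\kappa$ is the value of a search problem that involves neither $K$ nor $n$, and whose strategies are stopping times of a single Brownian motion. Plans for the search problem yield asymptotically minimax policies, and priors for it yield asymptotically least favorable priors. The same constant governs non-parametric classes of rewards. In particular, minimax regret for rewards in $[0,1]$ is $(\kappa/2+o(1))\sqrt{Kn}$. We also prove that $0.9045<\kappa<1$, and that the usual priors with one good arm are not least favorable.
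\end{abstract}
\maketitle

\section{Introduction}

In a bandit experiment, a decision maker (DM) pulls one of $K$ arms in each of $n$ periods and receives a reward from the unknown distribution of that arm. Regret is the expected shortfall in total reward relative to always pulling the best arm. Its minimax value is of order $\sqrt{Kn}$. For rewards in $[0,1]$, \citet{acfs} proved the lower bound $\sqrt{Kn}/20$, and \citet{ab} matched the rate with the MOSS algorithm. The upper bound has since been reduced to $\sqrt{2Kn}$ \citep{ls19,zl}. Bounds this far apart cannot tell us whether a given policy is close to optimal, or which instances are the hardest.

Sharper results are available when there are very few arms. The two-armed problem was studied by \citet{vogel}, \citet{fvz} and \citet{bather}. \citet{kol} evaluates its minimax risk numerically, and \citet{kk} solve a symmetric version. \citet{adu} characterizes minimal Bayes risk for any fixed $K$ by a partial differential equation (PDE) in $2K+1$ variables, and defines minimax risk by maximizing over the prior. He computes this value for one unknown arm, and leaves the least favorable prior with several arms open. The dimension of the PDE grows with $K$, so it does not reveal the constant in front of $\sqrt{Kn}$. To our knowledge, the literature has not established that such a constant exists.

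This paper shows that it exists and identifies it. We let $K\to\infty$ and $n/K\to\infty$, with no restriction on the relative rates. Minimax regret is then asymptotic to $\kappa\sigma\sqrt{Kn}$, where $\kappa$ is the value of a search problem. In that problem, finitely many good arms are hidden in a continuum of ordinary ones. The DM applies the same sequential test to every arm, and revises the test as good arms are discovered. No assumption of this kind is placed on the bandit itself: the mean rewards are arbitrary, and the DM may use any policy. The result holds for Gaussian rewards, for bounded rewards, and for general sub-Gaussian rewards with a variance bound.

The search problem also describes the hardest instances. Standard lower bounds hide one good arm among identical bad ones, a prior studied by \citet{rodman}. We show that priors with one good arm give the constant $0.9025\ldots$ at best, and that $\kappa$ is strictly larger. The reason is that, having found a good arm, the DM must decide whether to look for a better one. A least favorable prior makes this second decision difficult as well.

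The proof has two parts. For the lower bound, we show that a policy that coordinates all $K$ arms does no better than one that treats the arms separately and shares only the list of discoveries. For the upper bound, we show that an arbitrary instance can be turned into an instance of the search problem at negligible cost.

Several ingredients have antecedents. The search for a Brownian motion with positive drift goes back to \citet{zig}; see also \citet{bk}. Tests that never stop under one of the hypotheses are discussed by \citet{robbins}. \citet{berry} and \citet{bp} analyze infinitely many arms with independent means from a known prior. Our decoupling lemma builds on the Lagrangian relaxation of \citet{whittle} and \citet{ww}. The Brownian scaling and the reduction to Gaussian rewards are in the spirit of \citet{adu} and \citet{ly}.

Our characterization of $\kappa$ is variational. We do not obtain a closed form, and the policies that attain $\kappa$ are not tuned for use at moderate $K$.

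\section{Many-armed asymptotics and statistical risk}\label{sec:setup}

Arm $k$ has a stack of iid rewards $Y^{(k)}_1,Y^{(k)}_2,\dots$ with mean $a_k$, and each pull reveals the next one. The stacks are independent. A policy $\pi$ chooses the arm $A_j$ in period $j$ using past observations and independent randomization. For a class $\mathcal P$ of reward distributions, minimax regret is
\[
R^*_{K,n}(\mathcal P):=\inf_\pi\ \sup_{P_1,\dots,P_K\in\mathcal P}\ \E\sum_{j=1}^n\Big(\max_k a_k-a_{A_j}\Big).
\]
Set $N:=n/K$. Unless stated otherwise, limits are taken along an arbitrary sequence with $K\to\infty$ and $N\to\infty$.

\subsection{Scaling and risk}

Let $\sigma^2$ be the variance of the rewards, or a known upper bound on it. We count each pull as $1/N$ units of time, so that the experiment lasts for time $K$. Define
\[
\mu_k:=\frac{\sqrt N}{\sigma}\Big(a_k-\frac12\Big),\qquad
X_k(q):=\frac{1}{\sigma\sqrt N}\sum_{i=1}^{\lfloor Nq\rfloor}\Big(Y_i^{(k)}-\frac12\Big).
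\]
Under Gaussian rewards, $X_k$ is a Brownian motion with drift $\mu_k$, observed at multiples of $1/N$. From now on the `mean' of an arm refers to $\mu_k$. Let $\mu^*:=\max_k\mu_k$, and let $q_k$ be the total time spent on arm $k$. The \emph{risk} of a policy is its regret divided by $\sigma\sqrt{Kn}$. Since $\sum_kq_k=K$, for any integrable random variable $\hat x$ the risk equals
\begin{equation}\label{eq:risk}
\E\Big[\frac1K\sum_k(\mu^*-\mu_k)q_k\Big]
=\E\Big[\mu^*-\hat x+\frac1K\sum_k(\hat x-\mu_k)q_k\Big].
\end{equation}

\subsection{Heuristics}

A typical arm is observed for a time of order one, which is too short to learn its mean. Two other things can be learned cheaply from a small fraction of the arms. One is the distribution $\nu$ of the means across arms. The other is an arm, of mean $y$ say, that only a bounded number of arms can beat. What remains is to find these few better arms.

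Suppose that the DM samples each arm until a stopping time $\tau$ rejects it. An arm that is not rejected for a very long time has a known mean. If $\hat x$ is the best mean found in this way, (\ref{eq:risk}) splits the risk into the loss $\mu^*-\hat x$ from missing the best arm and the cost of the search. By the law of large numbers, the latter is close to $\int(\hat x-\mu)\E_\mu[\tau]\,d\nu(\mu)$.

\subsection{The search problem}\label{sec:search}

An \emph{environment} is a triple $\env=(\nu,y,m_0)$ with the following components. The \emph{bulk distribution} $\nu$ is a finitely supported probability on $\mathbb R$. The \emph{outside option} is a number $y\ge\max\operatorname{supp}\nu$. A \emph{configuration} $\xi$ is a finite, possibly empty, multiset of numbers larger than $y$; these are the means of the \emph{rare arms}. The prior $m_0$ is a finitely supported distribution on configurations. Write $x^*:=\max(\{y\}\cup\xi)$.

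Under $\PP_x$, let $B$ be a Brownian motion with drift $x$ and unit variance, and let $U$ be an independent uniform variable. Stopping times take values in $[0,\infty]$ and refer to the filtration generated by $U$ and $B$.

A \emph{plan} $\alpha$ consists of a number of rounds $J$ and a stopping time $\tau_H$ for each \emph{history} $H=(D_1,\dots,D_{j-1})$, $1\le j\le J$, where the $D_i$ are finite multisets. We require that $\tau_H\le\tau_{H'}$ whenever $H'$ extends $H$, and that $\int\E_\mu[\tau_H]\,d\nu(\mu)<\infty$ for all $H$.

A plan is played against $\xi$ as follows. Each rare arm, of mean $x$, receives its own independent copy of $(B,U)$ drawn from $\PP_x$. If $H$ is the history at the start of round $j$, a rare arm is \emph{discovered} when $\tau_H=\infty$ on its copy. The multiset $D_j$ lists the means of the arms discovered for the first time in round $j$. Let $\tau$ be the stopping time used in the last round, and let $\hat x$ be the maximum of $y$ and all the discovered means. Both depend on the random history. The loss is
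\begin{equation}\label{eq:loss}
x^*-\hat x+\int(\hat x-\mu)\,\E_\mu[\tau]\,d\nu(\mu),
\end{equation}
where $\E_\mu$ applies the realized rule $\tau$ to a new path. Let $V_\alpha(\nu,y,\xi)$ be the expectation of (\ref{eq:loss}). The value of the environment, and the constant $\kappa$, are
\begin{equation}\label{eq:kappa}
V^*(\env):=\inf_\alpha\sum_\xi m_0(\xi)V_\alpha(\nu,y,\xi),\qquad
\kappa:=\sup_{\env}V^*(\env).
\end{equation}
Adding a constant to all the means leaves $V^*(\env)$ unchanged.

\subsubsection*{Discussion}
A rule can reject every bulk arm in finite expected time and still never reject a rare arm with positive probability. The basic example is the linear boundary $\tau=\inf\{q:B(q)\le\theta q-b\}$ with $b>0$, for which
\begin{equation}\label{eq:linear}
\E_\mu[\tau]=\frac{b}{\theta-\mu}\quad(\mu<\theta),\qquad
\PP_x(\tau<\infty)=e^{-2b(x-\theta)_+}.
\end{equation}
The search problem has no time budget. The horizon enters through the weight of one on $x^*-\hat x$, and through the price $\hat x-\mu$ that is charged, after the fact, for time spent on bulk arms.

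\section{Formal properties under Gaussian rewards}

Let $\mathcal G_\sigma:=\{\mathcal N(a,\sigma^2):a\in[0,1]\}$, with $\sigma$ fixed and known. All proofs are in Appendix \ref{app:proofs}.

\subsection{Bayes risk}

An environment $\env$ induces a prior on the $K$ means. The first arm has the known mean $y$. A configuration is drawn from $m_0$, and its elements are assigned to distinct arms chosen uniformly from the others. The remaining arms have iid means drawn from $\nu$. Let $V^*_{K,n}(\env)$ denote the minimal Bayes risk under this prior, over all policies.

\begin{thm}\label{thm:bayes}
Under Gaussian rewards, $V^*_{K,n}(\env)\to V^*(\env)$ for every environment $\env$.
\end{thm}

\subsection{Minimax risk}

Our main result says that nature gains nothing from any other kind of prior. For an integer $j\ge1$, let $\kappa_j$ be the supremum in (\ref{eq:kappa}) over environments that have at most $j^{12}$ rare arms and in which all means, including $y$, lie in the finite grid $j^{-60}\mathbb Z\cap[0,4j^2]$.

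\begin{thm}\label{thm:minimax}
As $K\to\infty$ and $n/K\to\infty$,
\[
\frac{R^*_{K,n}(\mathcal G_\sigma)}{\sigma\sqrt{Kn}}\longrightarrow\kappa .
\]
Furthermore, $0\le\kappa-\kappa_j\le C/j$ for a universal constant $C$.
\end{thm}

Thus nature can come within any tolerance of the minimax risk using a discrete prior in which the number of rare arms and the number of distinct means do not grow with $K$. The exponents in the definition of $\kappa_j$ have not been optimized.

The theorems also cover the diffusion regime, in which $n\to\infty$ first. Let $\bar V_K^*$ be the minimax risk of \citet{adu} for $K$ arms with variance $\sigma^2$. This is the supremum, over compactly supported priors on the $\sqrt n$-scaled means, of the limit of minimal Bayes regret divided by $\sqrt n$. It is at most $\liminf_nR^*_{K,n}(\mathcal G_\sigma)/\sqrt n$, and the priors of Theorem \ref{thm:bayes} are among those in the supremum. Letting $n$ grow sufficiently fast with $K$, we obtain $\bar V_K^*/(\sigma\sqrt K)\to\kappa$.

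\subsection{The size of the constant}

Define
\[
\kappa_{\rm one}:=\max_{a>0}\frac2a\big(1-e^{-a^2/2}\big)=0.9025\ldots
\]

\begin{thm}\label{thm:bounds}
(i) The supremum of $V^*(\env)$ over environments with $y=\max\operatorname{supp}\nu$ and at most one rare arm equals $\kappa_{\rm one}$. (ii) $0.9045<\kappa<1$. In particular, $\kappa>\kappa_{\rm one}$.
\end{thm}

Against one rare arm, it is optimal to stop searching at the first discovery. Nature can exploit this by occasionally supplying several good arms together with one much better arm. The lower bound in (ii) comes from a prior of this kind.

\section{Algorithms}\label{sec:alg}

We now describe a policy whose worst-case risk is at most $\kappa+C\ep+o(1)$. Let $\ep=1/j$ for a large integer $j$, and set
\[
M=\ep^{-2},\qquad r=\ep^{-12},\qquad \ell=\ep^{-36},\qquad h=\ep^{60},\qquad \Gamma=h\mathbb Z\cap[0,4M].
\]
Fix $\nu$ and $y$ on $\Gamma$. There are finitely many configurations of at most $r$ points of $\Gamma$ above $y$. The risk vectors of finite mixtures of plans form a convex set. By the separating hyperplane theorem, some mixture therefore satisfies
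\begin{equation}\label{eq:mixed}
\E_\alpha V_\alpha(\nu,y,\xi)\le\kappa_j+\ep\quad\text{for all these configurations }\xi,
\end{equation}
where $\E_\alpha$ averages over the mixture.

Every step below uses fresh rewards, and $X$ denotes the cumulative sum within that step. Times are rounded up to multiples of $1/N$. To \emph{estimate} a mean is to pull the arm for time $q=\sqrt K$ and record $X(q)/q$. To \emph{select} from a run of MOSS is to take the arm pulled in a uniformly random period of the run. The policy halts when total time $K$ is reached.

\medskip
\noindent\textbf{Algorithm 1.}
\begin{enumerate}
\item \emph{Locate the best mean.} Run MOSS on all arms three times, each for time $\ep^2K$, and select one arm from each run. Call these the anchors, and estimate their means. Translate all later rewards, and hence all means, so that the largest estimate becomes $2M$.

\item \emph{Remove very poor arms.} Pull each arm for time $2\ep^3$, discarding it as soon as $X(q)\le Mq-\ep$. The other arms are the survivors.

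\item \emph{Estimate the environment.} Let $\mathcal C$ consist of the anchors and a uniformly random set of $\lceil\ep^{11}K\rceil$ of the $K$ arms. Run MOSS on $\mathcal C$ for time $\ep^3K$, select an arm and estimate its mean. Add $2\ep$ and round to the nearest point of $\Gamma$ to obtain $y$. Next draw $\lceil K^{1/4}\rceil$ of the $K$ arms with replacement. Record $0$ for a discarded arm. For a survivor, record its estimated mean, rounded to the nearest point of $\Gamma\cap[0,y]$. Let $\nu$ be the empirical distribution of these records. Draw $\theta$ uniformly from $[y+\ep,y+2\ep]$.

\item \emph{Search.} Draw a plan from the mixture (\ref{eq:mixed}). Give each survivor $k$ a uniform variable $U_k$, and convert its rewards, as needed, into an approximately Brownian path $B_k$ on $[0,\ell]$, using Lemma \ref{lem:gauss}(i) with $\delta=\ep^3$. In a round with history $H$, follow each path up to time $\tau_H\wedge\ell$.

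The first time an arm has $\tau_H>\ell$, test it. That is, pull it for time $\sqrt K$, and drop it from the search as soon as $X(q)\le\theta q-\ep^{-17}$. If it passes, estimate its mean, round this to the nearest $z_k\in\Gamma$, and extend $B_k$ beyond $\ell$ by a simulated Brownian motion with drift $z_k$. Such an arm is reported as a discovery, with mean $z_k$, in the first round in which $\tau_H=\infty$ on its extended path. End the search early if a reported mean is at most $y$, or if there are more than $r$ discoveries.

\item \emph{Exploit.} For the remaining time, run MOSS on $\mathcal C$ together with the discovered arm, if any, that has the largest $z_k$.
\end{enumerate}
\medskip

In the first three stages, the DM learns enough to know which search problem she faces. Their contribution to risk is $O(\ep)$. Letting $\ep\to0$ sufficiently slowly gives an asymptotically minimax sequence of policies.

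\section{The non-parametric setting}

Fix $\varsigma\ge\sigma$. Let $\mathcal P_{\sigma,\varsigma}$ be the class of distributions with expectation $a\in[0,1]$ and variance at most $\sigma^2$ that satisfy $\E e^{\lambda(Y-a)}\le e^{\lambda^2\varsigma^2/2}$ for all $\lambda$. Different arms may have different shapes and different unknown variances.

\begin{thm}\label{thm:np}
Suppose $K\to\infty$ and $n/K\to\infty$. Then:

(i) $R^*_{K,n}(\mathcal P_{\sigma,\varsigma})=(\kappa+o(1))\,\sigma\sqrt{Kn}$.

(ii) If $\mathcal P$ is the class of Bernoulli distributions, or of all distributions on $[0,1]$, then $R^*_{K,n}(\mathcal P)=(\kappa/2+o(1))\sqrt{Kn}$.
\end{thm}

The constant depends on the variance bound alone, and not on the tail parameter $\varsigma$. Algorithm 1 attains it in both cases. By Theorem \ref{thm:bounds}, the constant for rewards in $[0,1]$ lies strictly between $0.452$ and $1/2$.

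\section{Conclusion}

With many arms, the minimax bandit problem reduces to a search problem for a single Brownian motion. The reduction gives the sharp constant in the $\sqrt{Kn}$ law, along with policies and priors that attain it asymptotically. Two questions remain.

\textit{Solving the search problem.} We have not evaluated $\kappa$ beyond the bounds of Theorem \ref{thm:bounds}. We also do not know whether the supremum in (\ref{eq:kappa}) is attained, or whether $\nu$ may be taken to be a point mass.

\textit{Finite samples.} Algorithm 1 was designed for ease of analysis. It would be useful to have a simpler policy with the same limit and an explicit error term.

\appendix

\section{Proofs}\label{app:proofs}

Theorems \ref{thm:bayes}, \ref{thm:minimax} and \ref{thm:np} follow from Propositions \ref{prop:lower} and \ref{prop:upper}. The proof of Theorem \ref{thm:bounds}, in Section \ref{app:bounds}, does not use either proposition. The supporting lemmas are in Appendix \ref{app:lemmas}.

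\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Suppose the rewards are Gaussian with variance $\sigma^2$, or Bernoulli with $\sigma=1/2$. Then $\liminf V^*_{K,n}(\env)\ge V^*(\env)$ for every environment $\env$.
\end{prop}

\begin{proof}
Let $\mathcal X$ be the set of means that occur in the support of $m_0$. If it is empty, $V^*(\env)=0$ and there is nothing to prove. In this proof, $r$ is the largest size of a configuration and $C$ depends only on $\env$. The integer $\ell\ge r+2$ is held fixed as $K,N\to\infty$. Sums over $k$ omit the outside option; the difference between $K-1$ and $K$ affects only $o(1)$ terms.

Divide the beginning of each stack into $\ell^2$ \emph{blocks} of $\lceil N/\ell\rceil$ rewards. Let $Q_x$ be the joint law of these blocks when the mean is $x$. Set $Q:=\int Q_\mu\,d\nu(\mu)$ and $\Lambda_x:=dQ_x/dQ$, and let $\Lambda_{x,k}$ be the value of $\Lambda_x$ on arm $k$. The $\chi^2$ divergence between single rewards with two given means is $O(1/N)$. Hence $\Lambda_x$ has a second moment under $Q$ that is bounded uniformly in $N$.

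We generate the rest of each stack as follows. Every arm has a \emph{bulk continuation}, obtained by drawing a mean from the $\nu$-posterior given its $\ell^2$ blocks, and then drawing iid rewards with that mean. It also has an iid \emph{$x$-continuation} for each $x\in\mathcal X$. A bulk arm uses its bulk continuation, and $\mu_k$ is the mean drawn there. A rare arm of mean $x$ uses its $x$-continuation. This gives the correct joint law of means and rewards. The randomness used for the continuations, for the outside option and by the policy is called auxiliary.

\subsubsection*{Step 1 (Reduction to finitely many rounds)}
Fix a policy $\pi$. We define a reader who works in $J:=\ell+r+2$ rounds. An arm is \emph{complete} once all its blocks have been read. At the end of each round, the locations and means of the newly completed rare arms are announced.

In each round the reader simulates $\pi$ from the first period, always with the same auxiliary randomness. She reuses the blocks already read, and reads a new block when $\pi$ needs it. For a complete arm, she uses the $x$-continuation if it has been announced with mean $x$, and the bulk continuation otherwise. The round ends when the simulation is finished or $K$ new blocks have been read.

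If a round ends without an announcement, every continuation used in it was the right one. The simulation in that round therefore agrees with the true run of $\pi$. The true run needs at most $\sum_k(\ell q_k+1)\le K(\ell+1)$ blocks. At least $\ell+2$ rounds end without an announcement, so one of them finishes the true run. Blocks that the true run does not need are read only in the other rounds, of which there are at most $r$. Let $i_k$ be the final number of blocks read from arm $k$. It follows that
\begin{equation}\label{eq:waste}
\frac1K\sum_k\Big(\frac{i_k}{\ell}-q_k\Big)_+\le\frac{r+1}{\ell}.
\end{equation}

Apply (\ref{eq:risk}) with $\hat x$ equal to the maximum of $y$ and the announced means. Here $\mu^*=x^*$. The only negative terms in the sum come from incomplete rare arms. These have $q_k\le2\ell$ for large $N$, so they contribute $o(1)$. For the bulk arms we use (\ref{eq:waste}) to replace $q_k$ with $i_k/\ell$.

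Let $\tilde\mu_k$ be the $\nu$-posterior mean given the first $i_k$ blocks of arm $k$. Condition on the locations and means of the rare arms. For a bulk arm, the event $\{i_k=i\}$ is determined by its first $i$ blocks and by variables independent of its mean and its stack. Hence $\E[\mu_ki_k]=\E[\tilde\mu_ki_k]$. Adding back at most $r$ bounded terms for the rare arms, we find that the Bayes risk of $\pi$ is at least
\begin{equation}\label{eq:step1}
\E\big[x^*-\hat x+\hat xT-S\big]-\frac C\ell-o(1),\qquad
T:=\frac1K\sum_k\frac{i_k}\ell,\quad S:=\frac1K\sum_k\frac{i_k\tilde\mu_k}\ell .
\end{equation}
Since $T\le J/\ell\le2$, the variable in brackets is bounded by $C$.

\subsubsection*{Step 2 (Removing the locations of the rare arms)}
Consider a second model. In it, the blocks of all the arms are iid with law $Q$, independently of $\xi$. Each $x\in\xi$ is then placed, independently, on arm $k$ with probability $\Lambda_{x,k}/\sum_l\Lambda_{x,l}$. If two land on the same arm, both are announced and the reader uses the continuation of the larger.

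Given $\xi$, the density of the blocks and locations in the second model, relative to the first, is
\[
(1+o(1))\prod_{x\in\xi}\Big(\frac1K\sum_k\Lambda_{x,k}\Big)^{-1}.
\]
Under the first model this tends to one in probability. Indeed, the terms $\Lambda_{x,k}$ from bulk arms are iid with mean one and bounded variance, and the at most $r$ other terms are bounded in probability. The two models therefore merge in total variation, and we may evaluate (\ref{eq:step1}) in the second.

In the second model, suppose that a rare arm of mean $x$ is announced in some round. Conditionally on this, its location is drawn from the arms completed in that round, with probabilities proportional to $\Lambda_{x,k}$. These probabilities depend only on blocks already read. So it is equivalent to announce only the means, and to let the reader draw the locations using further auxiliary randomness.

After this change, the blocks and the auxiliary randomness determine what the reader does after every history $H$ of announced means. If an announcement is impossible given the blocks read, she reads nothing more. The histories with at most $r$ announcements from $\mathcal X$ form a finite tree that does not depend on $K$ or $N$. Let $i^H_k$ be the block counts at the end of the round played at $H$. Define $T_H$ and $S_H$ from these counts as in (\ref{eq:step1}), and set
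\[
G_H(x):=\frac{\sum_k\Lambda_{x,k}\I\{i_k^H=\ell^2\}}{\sum_k\Lambda_{x,k}},\qquad
Z:=\big(T_H,S_H,(G_H(x))_{x\in\mathcal X}\big)_H .
\]

Write $\xi=\{x_1,\dots,x_p\}$. A pattern $(j_1,\dots,j_p)\in\{1,\dots,J,\infty\}^p$ of announcement rounds determines $\hat x$, and the history $H_j$ at the start of each round $j$. Given the blocks and the auxiliary randomness, its probability is $\prod_iw_i$, where
\[
w_i=\begin{cases}G_{H_{j_i}}(x_i)-G_{H_{j_i-1}}(x_i)&\text{if }j_i\le J,\\ 1-G_{H_J}(x_i)&\text{if }j_i=\infty,\end{cases}
\qquad G_{H_0}:=0 .
\]
The expectation in (\ref{eq:step1}) is thus $\E[\Phi(Z)]+o(1)$, where $\Phi$ is the fixed polynomial
\begin{equation}\label{eq:Phi}
\Phi(Z):=\sum_\xi m_0(\xi)\sum_{(j_1,\dots,j_p)}\Big(\prod_iw_i\Big)\big(x^*-\hat x+\hat xT_{H_J}-S_{H_J}\big).
\end{equation}

\subsubsection*{Step 3 (Decoupling the arms)}
Consider randomized stopping times $i_H\le\ell^2$ for the blocks of a single arm, non-decreasing along the tree. Let $A_N$ be the set of vectors that they generate through
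\[
T_H=\int\E_{Q_\mu}\Big[\frac{i_H}\ell\Big]d\nu(\mu),\qquad
S_H=\int\mu\,\E_{Q_\mu}\Big[\frac{i_H}\ell\Big]d\nu(\mu),\qquad
G_H(x)=Q_x(i_H=\ell^2).
\]
Apply Lemma \ref{lem:decouple} to the function that maps the first $i$ blocks of an arm to
\[
\big(i/\ell,\ i\tilde\mu/\ell,\ (\Lambda_x\I\{i=\ell^2\})_{x\in\mathcal X}\big).
\]
Since $K^{-1}\sum_k\Lambda_{x,k}\to1$ in probability, it gives $\operatorname{dist}(Z,A_N)\to0$ in probability, uniformly over $\pi$. The vector $Z$ is bounded and has $T_H\le2$ for all $H$. Therefore
\begin{equation}\label{eq:step3}
\E[\Phi(Z)]\ge\inf\{\Phi(z):z\in A_N,\ T_H\le3\text{ for all }H\}-o(1).
\end{equation}

\subsubsection*{Step 4 (Construction of a plan)}
Take any $z$ in this infimum, with stopping times $i_H$. By (\ref{eq:Phi}), $\Phi(z)$ is the expected loss in a version of the search problem where arms produce blocks and a rare arm is discovered upon completion.

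Use Lemma \ref{lem:gauss}(ii) to generate blocks from the increments of $B$ over intervals of length $1/\ell$. Fix $\theta\in(y,\min\mathcal X)$. Set $\tau_H=i_H/\ell$ if $i_H<\ell^2$, and otherwise
\[
\tau_H=\ell+\inf\{q:B(\ell+q)-B(\ell)\le\theta q-\sqrt\ell\}.
\]
This is a plan. A bulk arm is completed with probability at most $3/\ell+o(1)$. By (\ref{eq:linear}), the last test adds at most $C/\sqrt\ell+o(1)$ to its expected sampling time, and rejects a rare arm with probability at most $e^{-\sqrt\ell/C}$. The histories in the two versions of the search problem can thus be coupled to agree outside an event of probability $re^{-\sqrt\ell/C}+o(1)$. The losses are bounded by $C$. Hence
\[
V^*(\env)\le\Phi(z)+C/\sqrt\ell+o(1),
\]
uniformly in $z$. Combine this with (\ref{eq:step1}) and (\ref{eq:step3}), and let $\ell\to\infty$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
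For all sufficiently large $j=1/\ep$, the risk of Algorithm 1 is at most $\kappa_j+C\ep+o(1)$, uniformly over reward distributions in $\mathcal P_{\sigma,\varsigma}$. The constant $C$ depends only on $\varsigma/\sigma$.
\end{prop}

\begin{proof}
The $o(1)$ terms are for fixed $\ep$, and are uniform over the reward distributions. Write $\Delta_k:=\mu^*-\mu_k$, and note that $\Delta_k/N\le1/(\sigma\sqrt N)=o(1)$. The \emph{cost} of pulling arm $k$ for time $q$ is $\Delta_kq/K$, so the risk is the expected total cost. We give each step its own independent stacks, drawn in advance whether or not the step is carried out.

We use the following bound \citep[Theorem 9.1]{ls}. With $k$ arms, $1$-sub-Gaussian rewards and $n'$ periods, the regret of MOSS is at most $39\sqrt{kn'}$ plus the sum of the gaps. In our units, suppose MOSS is run for time at most $tK$ on at most $\rho K$ arms. Its expected cost, measured relative to the best of those arms, is then at most
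\begin{equation}\label{eq:moss}
C\sqrt{\rho t}+o(1).
\end{equation}

\subsubsection*{Step 1 (Cost of the first three stages)}
By (\ref{eq:moss}), the runs of MOSS in stage 1 cost $C\ep+o(1)$. The gaps of the three anchors are independent, with expectations at most $C/\ep$ for large $N$. Estimating their means therefore costs $o(1)$, and the smallest gap $\Delta_0$ satisfies $\PP(\Delta_0>t)\le(C/(\ep t))^3$.

Let $\eta$ be the largest absolute error of the three estimates, so that $\E\eta^2=o(1)$. Set $W:=2M+\Delta_0+\eta$. From here on, means are measured after the translation. Then $2M-\eta\le\mu^*\le W$. Thus $W$ bounds the gap of the best anchor, and the gap of every arm with a non-negative mean. The tail bound for $\Delta_0$ gives
\[
\PP(W>3M)\le C\ep^3+o(1),\qquad \E(W-3M)_+\le C\ep+o(1).
\]
Call an event \emph{negligible} if its probability is at most $C\ep^3+o(1)$. It follows that
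\begin{equation}\label{eq:negl}
\E[W\I_F]\le C\ep+o(1)\quad\text{for every negligible event }F.
\end{equation}

Call an arm \emph{low} if $\mu_k<0$, and write $g_k:=M-\mu_k>M$ for such an arm. In stage 2, the arms that are not low cost at most $(2\ep^3+1/N)W$ in total. For a low arm, Lemma \ref{lem:line}(ii) bounds the product of $\Delta_k$ and the expected sampling time, given stage 1, by
\[
C(W+g_k)(\ep/g_k+1/g_k^2)+2\Delta_k/N\le C\ep(W/M+1)+o(1).
\]
So stage 2 has expected cost at most $C\ep+o(1)$. By the same lemma, a low arm survives with probability at most $\exp(-g_k^2\ep^3/C)$. Since $M^2\ep^3=1/\ep$,
\begin{equation}\label{eq:D}
\E[D]\le C\ep^{100},\qquad\text{where }D:=\frac1K\sum_{\text{low survivors}}g_k .
\end{equation}

Let $y^*$ be the largest mean in $\mathcal C$. As $\mathcal C$ contains the anchors, $\mu^*-y^*\le W$. By (\ref{eq:moss}), the run of MOSS in stage 3 costs at most $\ep^3\E W+C\ep^7+o(1)$. The mean of the selected arm falls short of $y^*$ by at most $C\ep^4+o(1)$ in expectation, so estimating it costs $o(1)$. The estimates used for $\nu$ cost at most $CK^{-1/4}\E[W+D]=o(1)$. Altogether, the first three stages have expected cost at most $C\ep+o(1)$.

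\subsubsection*{Step 2 (A bounded version of the remaining cost)}
Let $t_k$ be the time spent on arm $k$ in stage 4. Let $t_{\rm end}$ be the length of stage 5, and $\mu_{\rm end}$ the best mean available in it. Define
\[
\Psi:=\frac1K\sum_k\big(\mu^*-(\mu_k)_+\big)t_k+\frac{t_{\rm end}}K(\mu^*-\mu_{\rm end}).
\]
Since $\sum_kt_k+t_{\rm end}\le K$, we always have $\Psi\le W$.

Given the first three stages, a low survivor has $\E t_k\le C\ell$. Indeed, $\theta-\mu_k\ge\ep$, so Lemma \ref{lem:line}(ii) bounds the length of its test, and estimating its mean at most doubles that length. By (\ref{eq:D}), and by (\ref{eq:moss}) applied to stage 5, the expected cost of the last two stages is at most $\E\Psi+C\ep+o(1)$. In view of (\ref{eq:negl}), we may disregard negligible events when bounding $\E\Psi$.

\subsubsection*{Step 3 (Accuracy of the estimated environment)}
Set $\bar\mu_k:=\min\{(\mu_k)_+,y\}$ for survivors, and $\bar\mu_k:=0$ for discarded arms. Outside a negligible event, the following statements hold.
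\begin{enumerate}
\item[(a)] $\eta\le1$, $\mu^*\le3M$, and a best arm survives.
\item[(b)] $y^*\le y\le y^*+3\ep$, and at most $r$ arms have a mean above $y$.
\item[(c)] No mean is within $\ep^{16}$ of $\theta$.
\item[(d)] The Wasserstein-1 distance between $\nu$ and the empirical distribution of $\bar\mu_1,\dots,\bar\mu_K$ is at most $3h$.
\end{enumerate}
For (a), use Step 1 and Lemma \ref{lem:line}(i): if $\mu^*\ge3M/2$, a best arm is discarded with probability at most $e^{-1/(C\ep)}$. For (b), Markov's inequality shows that the arm selected in stage 3 is within $\ep$ of $y^*$ outside a negligible event. All estimates in that stage are accurate to within $h$ with probability $1-o(1)$. Also, $\mathcal C$ misses all of the $r$ best arms with probability at most $(1-\ep^{11})^r\le e^{-1/\ep}$. Given (b), statement (c) fails with probability at most $2r\ep^{16}/\ep=2\ep^3$. Finally, (d) follows from the accuracy of the estimates and the uniform consistency of empirical distribution functions on $[0,4M]$.

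\subsubsection*{Step 4 (Comparison with the search problem)}
Condition on an outcome of the first three stages that satisfies (a)--(d). Let $\mathcal R$ be the set of survivors with $\mu_k>\theta$, so that $|\mathcal R|\le r$. By (c) and Lemma \ref{lem:line}, an arm in $\mathcal R$ would fail its test with probability at most $e^{-1/(C\ep)}$. For large $K$, any other survivor would pass with probability at most $\exp(-\ep^{32}\sqrt K/C)=o(1/K)$. So, outside a negligible event, exactly the arms in $\mathcal R$ would pass, and they have $|z_k-\mu_k|\le2h$.

Condition also on such values of $z_k$, $k\in\mathcal R$. They form a configuration $\xi$ covered by (\ref{eq:mixed}), and they are independent of the paths on $[0,\ell]$. Two Brownian motions on $[0,\ell]$ whose drifts differ by $u$ are within $|u|\sqrt\ell$ in total variation. By Lemma \ref{lem:gauss}(i), we can therefore couple the extended paths of the arms in $\mathcal R$ with independent paths drawn from $\PP_{z_k}$. The coupling does not involve the other arms, and fails with probability at most $2rh\sqrt\ell+o(1)$, which is negligible.

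Let $\hat x$ and $\tau$ result from playing the plan against $\xi$ on these exact paths. They are independent of the stage 4 data of all arms outside $\mathcal R$. Outside a negligible event, the algorithm produces the same history, as far as it runs. By (a), $\mu^*\le x^*+2\ep$. By (b), $\mu_{\rm end}\ge\hat x-3\ep$ if stage 5 is reached. Hence
\begin{equation}\label{eq:Psi}
\Psi\le x^*-\hat x+5\ep+\frac1K\sum_k\big(\hat x-(\mu_k)_+\big)_+\,t_k .
\end{equation}

We bound the expectation of the last sum. The at most $r$ arms with a mean above $y$ use time $O(\sqrt K)$ each, and contribute $o(1)$. The low survivors contribute at most $CM\ell D$, whose expectation is at most $C\ep$. Now take a survivor with $\mu_k\in[0,y]$. The stopping times are nested, so $t_k$ is at most $\tau(B_k,U_k)\wedge\ell+\ep^3+o(1)$, plus the length of its test if $\tau(B_k,U_k)>\ell$. By Lemma \ref{lem:line}(ii), the test has expected length at most $C\ep^{-33}=C\ep^3\ell$. Since $\ell\,\I\{\tau>\ell\}\le\tau\wedge\ell$, Lemma \ref{lem:gauss}(i) shows that, given $\hat x$ and the rule $\tau$, this bound on $t_k$ has expectation at most
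\begin{equation}\label{eq:tk}
(1+C\ep^3)\,\E_{\mu_k}[\tau\wedge\ell]+\ep^3+o(1).
\end{equation}

The function $\phi(\mu):=(\hat x-\mu)\E_\mu[\tau\wedge\ell]$ is non-negative on $[0,y]$. Whatever $\tau$ is, its Lipschitz constant is at most $CM\ell^{3/2}=C\ep^{-56}$. By (d),
\[
\frac1K\sum_k\phi(\bar\mu_k)\le\int\phi\,d\nu+C\ep^4\le\int(\hat x-\mu)\E_\mu[\tau]\,d\nu(\mu)+C\ep^4 .
\]
Substitute these bounds into (\ref{eq:Psi}), and use (\ref{eq:mixed}) and (\ref{eq:negl}). This gives
\[
\E\Psi\le(1+C\ep^3)(\kappa_j+\ep)+C\ep+o(1).
\]
The claim follows, since $\kappa_j\le\kappa<1$ by Theorem \ref{thm:bounds}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:bayes}, \ref{thm:minimax} and \ref{thm:np}}

For large $N$, the prior induced by an environment has all $a_k$ in $[0,1]$. Minimax risk is at least Bayes risk, so Propositions \ref{prop:lower} and \ref{prop:upper} give
\[
\kappa\le\liminf\frac{R^*_{K,n}(\mathcal G_\sigma)}{\sigma\sqrt{Kn}}
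\le\limsup\frac{R^*_{K,n}(\mathcal P_{\sigma,\varsigma})}{\sigma\sqrt{Kn}}\le\kappa_j+\frac Cj\le\kappa+\frac Cj .
\]
Letting $j\to\infty$ proves the limits in Theorems \ref{thm:minimax} and \ref{thm:np}(i). Taking $\varsigma=\sigma$ gives the bound on $\kappa-\kappa_j$, after enlarging $C$ to cover small $j$. Every distribution on $[0,1]$ belongs to $\mathcal P_{1/2,1/2}$, by Hoeffding's lemma. The same inequalities, with the Bernoulli case of Proposition \ref{prop:lower}, prove Theorem \ref{thm:np}(ii).

For Theorem \ref{thm:bayes}, it remains to attain $V^*(\env)$. Translate the means to be non-negative. Take $\ep$ so small that they are at most $M$, and that every rare mean exceeds $y+3\ep$. Run stage 4 of Algorithm 1 on all arms but the first, with $\theta=y+\ep$ and a plan that is $\ep$-optimal for $\env$. Round the estimates to the set of possible rare means in place of $\Gamma$. Afterwards, pull the best discovered arm, or the first arm if there is none. Step 4 above gives (\ref{eq:Psi}) and (\ref{eq:tk}) as before, with $\xi$ the true configuration. The bulk means are iid with law $\nu$ and independent of the history. Averaging (\ref{eq:tk}) over them shows that the Bayes risk is at most $(1+C\ep^3)(V^*(\env)+\ep)+C\ep+o(1)$. Let $\ep\to0$. \qed

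\subsection{Proof of Theorem \ref{thm:bounds}}\label{app:bounds}

\subsubsection*{Step 1 (Lower bounds)}
Take $\nu=\delta_0$ and $y=0$. If $\E_0\tau<\infty$, a change of measure, Jensen's inequality and Wald's identity give
\begin{equation}\label{eq:jensen}
\PP_x(\tau<\infty)=\E_0\big[e^{xB(\tau)-x^2\tau/2}\big]\ge e^{-x^2\E_0[\tau]/2}.
\end{equation}

Play any plan against the configuration $\{a\}$. Let $\tau$ be the last stopping time and set $T:=\E_0[\tau]$, which is random through the history. Let $T':=T\wedge1$ if the arm is discovered, and $T':=1$ otherwise. The loss is at least $aT'$.

Fix $t<1$. Among the stopping times used before any discovery, consider the last one whose $\PP_0$-expectation is at most $t$ (take $0$ if there is none). If $T'\le t$, this stopping time is infinite on the rare arm. By (\ref{eq:jensen}), $\PP(T'>t)\ge e^{-a^2t/2}$. So $T'$ stochastically dominates $S\wedge1$, where $S$ is exponential with rate $a^2/2$. The expected loss is therefore at least $(2/a)(1-e^{-a^2/2})$. This proves the lower bound in (i).

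Now set $a=1.6$, and play the same plan against seven arms of mean $1.6$ and one of mean $3.6$. Fix one of the seven, and define $\tau,T,T'$ from its path as above. If $\tau$ is finite on all the other arms, the play coincides with the play against this arm alone. By (\ref{eq:jensen}), this has conditional probability at least $e^{-\lambda T}$, where $\lambda=6(1.28)+6.48=14.16$. If the fixed arm is also discovered, it is the only discovery, and the loss is at least $2$. These events are disjoint across the seven arms. The expected loss is thus at least $14\,\E[e^{-\lambda T'}-e^{-\lambda}]$.

Give the two configurations prior probabilities $0.992$ and $0.008$. The Bayes risk of the plan is at least $\E[\varphi(T')]$, where
\[
\varphi(t):=1.5872\,t+0.112\,(e^{-\lambda t}-e^{-\lambda}).
\]
Since $0.112\lambda=1.58592<1.5872$, $\varphi$ is increasing on $[0,1]$. Hence
\[
\kappa\ge\E[\varphi(S\wedge1)]\ge1.24\,(1-e^{-1.28})+0.112\Big(\frac{1.28}{15.44}-e^{-14.16}\Big)>0.9045 .
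\]

\subsubsection*{Step 2 (A family of plans)}
Fix $0\le\beta<c$ and an environment. Translate the means so that $\max\operatorname{supp}\nu<c$ and $\int(c-\mu)^{-1}d\nu(\mu)=1/c$. This is possible because $\nu$ has finite support. For $\theta\ge c$, Jensen's inequality for the concave map $w\mapsto w/(1+(\theta-c)w)$ gives $\int(\theta-\mu)^{-1}d\nu(\mu)\le1/\theta$. By (\ref{eq:linear}), the linear boundary with parameters $(b,\theta)$ then satisfies
\begin{equation}\label{eq:cost}
\int(\hat x-\mu)\E_\mu[\tau]\,d\nu=b+b(\hat x-\theta)\int\frac{d\nu}{\theta-\mu}\le\frac{\hat xb}\theta
\quad\text{if }\hat x\ge\theta\text{ or }\theta=c .
\end{equation}

For $t\in(0,1]$, let $\tau_t$ be the linear boundary with $\theta_t:=\max\{\beta/t,c\}$ and $b_t:=t\theta_t$. These stopping times are non-decreasing in $t$. Set $\bar t:=1$ if $y\le c$, and $\bar t:=\beta/y$ otherwise. (We use $\beta=0$ only when $y\le c$.) The plan uses $t=\bar t/J,\,2\bar t/J,\dots,\bar t$ in turn, and stops increasing $t$ after the first discovery. A discovered arm has a mean above $\theta_t$ almost surely. So at the final value of $t$, either $\hat x\ge\theta_t$ or $t=1$. By (\ref{eq:cost}), the loss is at most $x^*-\hat x(1-t)$.

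If there is no rare arm, the loss is at most $y\bar t\le c$. Otherwise, fix a best rare arm, of mean $x=x^*$, and condition on the paths of the others. Let $t$ be the value at which the plan would end without the fixed arm. Then $t=1$ or $x\ge\theta_t$. Let $S:=\inf\{u:\tau_u=\infty\}$ on the path of the fixed arm. If this arm is discovered, then $S\le t$ and the loss is at most $x(S+1/J)$. If not, then $S\ge t$ and the loss is at most $xt+(1-t)(x-\theta_t)$. With $p_u:=e^{-2b_u(x-\theta_u)_+}$, the conditional expected loss is thus at most $F(x,t)+x/J$, where
\[
F(x,t):=x\int_0^tp_u\,du+(1-t)(x-\theta_t)p_t .
\]
If $x\le c$, the loss is at most $c$ in the limit $J\to\infty$. We conclude that
\begin{equation}\label{eq:F}
V^*(\env)\le\max\Big\{c,\ \sup\{F(x,t):x>c,\ x\ge\theta_t\}\Big\}.
\end{equation}

\subsubsection*{Step 3 (One rare arm)}
The maximizer $a$ in the definition of $\kappa_{\rm one}$ satisfies $e^u=1+2u$, where $u=a^2/2=1.256\ldots$ Take $\beta=0$ and $c=a/2<0.8$. For the environments in (i) we have $y<c$ and no other rare arm, so only $t=1$ occurs in Step 2. With $w:=2c(x-c)>0$,
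\[
F(x,1)=\frac1a\Big(1+\frac uw\Big)(1-e^{-w}).
\]
The derivative in $w$ has the sign of $1-u(e^w-1-w)/w^2$. This expression is decreasing and vanishes at $w=u$. So $F(x,1)\le(2/a)(1-e^{-u})=\kappa_{\rm one}$, which completes (i).

\subsubsection*{Step 4 (The bound $\kappa<1$)}
Take $\beta=2/5$ and $c=9/10$, so that $\theta_t=c$ for $t\ge4/9$. Write $g:=x-\theta_t\ge0$ and $z:=2\beta g=4g/5$.

Suppose first that $t\le4/9$. Then $x\ge c+g$, and integration by parts gives
\[
F(x,t)=\beta+ge^{-z}+\int_0^g2\beta e^{-2\beta v}\frac{\beta v}{x-v}\,dv .
\]
For $0\le v\le g$ we have $1/(x-v)\le(1+v/c)/(c+g)$. Therefore $F(x,t)\le A(g)$, where
\[
A(g):=\frac25+ge^{-z}+\frac{e^{-z}}{c+g}\Big[\frac12(e^z-1-z)+\frac{25}{18}\Big(e^z-1-z-\frac{z^2}2\Big)\Big].
\]
Expand $(c+g)e^z(1-A(g))$ in powers of $z$. For $i\ge3$, the coefficient of $z^i$ is $(0.54+0.75i-17/9)/i!>0$. Thus
\[
(c+g)e^z(1-A(g))\ge P(z),
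\]
where
\[
P(z):=0.54+0.165z-0.7925z^2+0.15z^3+0.068z^4+0.02z^5+0.004z^6 .
\]
The function $P(z)/z^2$ is convex on $(0,\infty)$. Its derivative is negative at $1.3$. At $1.4$ its value exceeds $0.014$ and its derivative lies in $(0,0.025)$. Its minimum therefore exceeds $0.011$. Hence $A(g)<1$ for all $g\ge0$. As $A$ is continuous and tends to $2/5$ at infinity, $\sup A<1$.

Suppose next that $t\in[4/9,1]$. Then $\partial_tF=cp_t(1-2g^2(1-t))$, which can change sign only from negative to positive. So it remains to bound
\[
F(x,1)=F(x,4/9)+\tfrac59e^{-z}(\psi(g)-g),\qquad\psi(g):=\frac{(0.9+g)(1-e^{-g})}g .
\]
For $g\ge2$ we have $\psi(g)\le1.45<g$, so $F(x,1)\le A(g)$. On $[0,2]$, $\psi$ is concave, because $se^{1-s}\le1$ implies
\[
e^g\psi''(g)=0.9\int_0^1s^2e^{g(1-s)}ds-1<0 .
\]
Its tangent at $g=3/4$ gives $\psi(g)\le1.015+0.195g$. Thus $\frac59(\psi(g)-g)\le0.564-0.559z$. Using $z^3\ge z^2-z/4$,
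\begin{align*}
(c+g)e^z(1-F(x,1))&\ge P(z)-(0.9+1.25z)(0.564-0.559z)\\
&\ge0.0324-0.0369z-0.09375z^2+0.15z^3\\
&\ge0.0324-0.0744z+0.05625z^2 .
\end{align*}
The last quadratic has a negative discriminant, so $F(x,1)$ is bounded away from one for $g\le2$. The right hand side of (\ref{eq:F}) does not depend on $\env$, and we have shown that it is less than one. \qed

\section{Supporting lemmas}\label{app:lemmas}

For a sequence $\zeta$, let $\zeta^{(i)}$ denote its first $i$ entries.

\begin{lem}\label{lem:decouple}
Let $\zeta_1,\dots,\zeta_K$ be iid copies of a random sequence $\zeta$ of length $I$. Let $f$ be an $\mathbb R^d$-valued function with $\E|f(\zeta^{(i)})|^2\le C_0$ for $0\le i\le I$. Fix a finite rooted tree.

At each node $H$, a reader starts from the entries uncovered at the parent of $H$ (none at the root). She repeatedly uncovers the next entry of some sequence, and at some point stops. Each decision depends only on the entries uncovered along the branch so far, and on independent randomization. Let $i_k^H$ be the resulting counts, and set $Z_H:=K^{-1}\sum_kf(\zeta_k^{(i_k^H)})$.

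Let $A$ be the set of vectors $(\E f(\zeta^{(i_H)}))_H$, where the $i_H$ are randomized stopping times for $\zeta$ that are non-decreasing along the tree. Then $\operatorname{dist}((Z_H)_H,A)\to0$ in probability as $K\to\infty$. For given $I$, $d$, $C_0$ and tree, the convergence is uniform over the reader, $f$ and the law of $\zeta$.
\end{lem}

\begin{proof}
Fix a unit vector $p=(p_H)_H$. Define functions $v_H$ by backward induction on the tree and on $i$:
\[
v_H(\zeta^{(i)}):=\max\Big\{p_H\cdot f(\zeta^{(i)})+\sum_{H'\text{ child of }H}v_{H'}(\zeta^{(i)}),\ \ \E\big[v_H(\zeta^{(i+1)})\mid\zeta^{(i)}\big]\Big\},
\]
where the second option is absent for $i=I$. All these variables have bounded second moments. Let $v_0$ be the value at the root with $i=0$. At each node, start where the parent stopped, and stop as soon as the first option attains the maximum. This defines a point $z\in A$ with $p\cdot z=v_0$.

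While the reader works at node $H$, the sum over $k$ of $v_H$, evaluated at the uncovered part of $\zeta_k$, is a supermartingale. This is because the sequences are independent and her decisions use only uncovered entries. Each of the $KI$ entries is uncovered at most once at $H$, so the martingale part has variance $O(K)$. Let $H^-$ denote the parent of $H$. Then
\[
Kp_H\cdot Z_H+\sum_{H'\text{ child of }H}\sum_kv_{H'}\big(\zeta_k^{(i_k^H)}\big)
\le\sum_kv_H\big(\zeta_k^{(i_k^H)}\big)
\le\sum_kv_H\big(\zeta_k^{(i_k^{H^-})}\big)+O_P(\sqrt K).
\]
Summing over $H$, the $v$ terms telescope, and
\[
p\cdot Z\le v_0+O_P(K^{-1/2})\le\sup_{z\in A}p\cdot z+O_P(K^{-1/2}).
\]
The set $A$ is bounded, and it is convex by randomization. Hence $\operatorname{dist}(Z,A)=\sup_{|p|=1}(p\cdot Z-\sup_{z\in A}p\cdot z)_+$. Since $\E|Z|$ is bounded, the claim follows by applying the last display to finite nets of unit vectors.
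\end{proof}

\begin{lem}\label{lem:line}
Consider an arm from $\mathcal P_{\sigma,\varsigma}$ with mean $\mu$. For $b>0$, let $\tau$ be the first multiple $q$ of $1/N$ with $X(q)\le\theta q-b$. Let $g:=|\theta-\mu|$. There is $C$, depending only on $\varsigma/\sigma$, such that:

(i) If $\mu>\theta$, then $\PP(\tau<\infty)\le e^{-bg/C}$.

(ii) If $\mu<\theta$, then $\PP(\tau>q)\le e^{-g^2q/C}$ for all multiples $q\ge2b/g$ of $1/N$. Consequently, $\E\tau\le C(b/g+1/g^2)+2/N$.
\end{lem}

\begin{proof}
Let $s:=\varsigma/\sigma$. For each $\lambda$, the process $\exp\{\lambda(X(q)-\mu q)-\lambda^2s^2q/2\}$ is a supermartingale along multiples of $1/N$. Part (i) is its maximal inequality with $\lambda=-2g/s^2$. In (ii), $\tau>q$ implies $X(q)-\mu q>gq-b\ge gq/2$, which has probability at most $e^{-g^2q/(8s^2)}$. Summing over $q$ bounds $\E\tau$.
\end{proof}

\begin{lem}\label{lem:gauss}
Fix $\delta>0$, a multiple $\ell$ of $\delta$, and a bounded set of means $\mu$.

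(i) The rewards of an arm from $\mathcal P_{\sigma,\varsigma}$, together with independent randomization, can be converted into a path $B$ on $[0,\ell]$ whose law is within $o(1)$ in total variation of a Brownian motion with drift $\mu$. Generating $B$ up to time $q$ requires pulling the arm for time at most $q+\delta+o(1)$. The conversion does not depend on the reward distribution, and the error is uniform over it.

(ii) Let the rewards be Gaussian with variance $\sigma^2$, or Bernoulli with $\sigma=1/2$. There is a Markov kernel, not depending on $\mu$, that maps $\mathcal N(\mu\delta,\delta)$ to within $o(1)$ in total variation of the law of $\lceil\delta N\rceil$ rewards with mean $\mu$.
\end{lem}

\begin{proof}
(i) Let $v\le1$ be the reward variance divided by $\sigma^2$. Estimate it by the sample variance $\hat v$ from $\lceil\sqrt N\rceil$ pulls. This takes time $o(1)$, and is uniformly consistent because fourth moments are bounded.

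Fix $\rho>0$. For each interval of length $\delta$, take the increment of $X$ over $\lceil\delta N\rceil$ fresh pulls. Add independent Gaussian noise with variance $\delta((1-\hat v)_++\rho)$. Along any sequence of distributions for which $(\mu,v)$ converges, Lyapunov's theorem shows that the increment of $X$ converges weakly to $\mathcal N(\mu\delta,v\delta)$. After convolution with the noise, the densities converge pointwise to that of $\mathcal N(\mu\delta,(1+\rho)\delta)$. By Scheff\'e's lemma the convergence holds in total variation, jointly for the $\ell/\delta$ increments. A subsequence argument makes it uniform.

Now let $\rho\to0$ sufficiently slowly with $N$, and fill in the intervals with independent Brownian bridges.

(ii) Apply the affine map, not depending on $\mu$, that undoes the scaling in the definition of $X$. For Bernoulli rewards, also round to the nearest feasible integer. The result is within $o(1)$ in total variation of the sum of the $\lceil\delta N\rceil$ rewards. This is immediate for Gaussian rewards, and is the de Moivre--Laplace local limit theorem for Bernoulli rewards. The sum is sufficient, so the individual rewards can then be drawn from their conditional law given the sum.
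\end{proof}

\end{document}
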